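\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\Bun}{\on{Bun}}
\nc{\LS}{\on{LS}}
\nc{\Shv}{\on{Shv}}
\nc{\Nilp}{\on{Nilp}}
\nc{\QCoh}{\on{QCoh}}
\nc{\Hom}{\on{Hom}}
\nc{\uHom}{\underline{\Hom}}
\nc{\Sym}{\on{Sym}}
\nc{\Spec}{\on{Spec}}
\nc{\Rep}{\on{Rep}}
\nc{\Gr}{\on{Gr}}
\nc{\IC}{\on{IC}}
\nc{\CT}{\on{CT}}
\nc{\Eis}{\on{Eis}}
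\nc{\Aut}{\on{Aut}}
\nc{\id}{\on{id}}
\nc{\rk}{\on{rk}}
\DeclareMathOperator*{\colim}{colim}
\nc{\Gch}{{\check G}}
\nc{\gch}{\check{\mathfrak g}}
\nc{\ZZ}{\mathbb Z}
\nc{\QQ}{\mathbb Q}
\nc{\FF}{\mathbb F}
\nc{\Gm}{\mathbb G_m}
\nc{\cC}{\mathcal C}
\nc{\cQ}{\mathcal Q}
\nc{\cO}{\mathcal O}
\nc{\cG}{\mathcal G}
\nc{\cK}{\mathcal K}
\nc{\cN}{\mathcal N}
\nc{\cS}{\mathcal S}
\nc{\cY}{\mathcal Y}
\nc{\sK}{\mathsf K}
\nc{\sS}{\mathsf S}
\nc{\La}{\Lambda}

\title{On the geometric Langlands conjecture with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Betti geometric Langlands conjecture with coefficients in $\ZZ$ over the locus of irreducible, unobstructed local systems with linearly reductive centralizer. The result holds for every semisimple group, and no prime is inverted. In particular, over a field of any characteristic, such a local system has a unique normalized Hecke eigensheaf; this is a semisimple perverse sheaf with the same characteristic cycle as in characteristic zero. In very good characteristic, this covers all irreducible local systems. We deduce these statements from a finiteness and duality theorem for cuspidal sheaves, which in turn follows from a vanishing theorem for Hecke functors with arbitrary coefficients.
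\end{abstract}

\maketitle

\section{Introduction}

\ssec{Automorphic sheaves and their coefficients}

Let $X$ be a smooth connected projective complex curve of genus $g\geq 2$. Unless stated otherwise, $G$ is a connected semisimple complex group. Its Langlands dual $\Gch$ is regarded as a split group over $\ZZ$.

\sssec{}
For a commutative ring $\La$, the \emph{automorphic side} of the Betti geometric Langlands correspondence \cite{BZN} is the DG category
$$\cC_\La:=\Shv_{\Nilp}(\Bun_G,\La)$$
of complexes of sheaves of $\La$-modules on $\Bun_G$ with singular support in the global nilpotent cone. It contains a distinguished object $W$, the \emph{Whittaker sheaf}. The \emph{spectral side} lives on the derived stack $\LS$ of $\Gch$-local systems on $X$, which is defined over $\ZZ$.

\sssec{}
When $\La$ is a field of characteristic zero, the geometric Langlands conjecture is now a theorem \cite{GLC}: there is an equivalence
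$$\cC_\La\simeq \on{IndCoh}_{\Nilp}(\LS_\La),$$
compatible with Hecke functors, that matches $W$ with the structure sheaf. The proof goes through D-modules and Kac--Moody algebras, so it says nothing about torsion. For instance, it leaves open the possibility of Hecke eigensheaves modulo $\ell$ that do not come from characteristic zero. It also does not tell us whether an irreducible eigensheaf stays irreducible modulo $\ell$.

\sssec{}
Let $\LS^\circ\subseteq\LS$ be the open substack whose geometric points are the local systems $\sigma$ such that:
\begin{itemize}
\item $\sigma$ is \emph{irreducible}, that is, it admits no reduction to a proper parabolic subgroup;
\item $\sigma$ is \emph{unobstructed}, that is, $H^2(X,\gch_\sigma)=0$;
\item the centralizer of $\sigma$, a finite group scheme, is linearly reductive.
\end{itemize}
This stack is smooth over $\ZZ$. The Hecke action allows us to localize $\cC_\La$ to $\LS^\circ$ (see Section \ref{ssec:spectral}); we denote the result by $\cC_\La^\circ$. Here is our main result.

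\begin{mainthm}\label{thm:A}
For every commutative ring $\La$, the action on the Whittaker sheaf defines an equivalence
$$\QCoh(\LS^\circ_\La)\xrightarrow{\ \simeq\ }\cC^\circ_\La,\qquad \cG\mapsto\cG\otimes W.$$
\end{mainthm}

\begin{example}
In very good characteristic (for instance $\ell\nmid n$ for $SL_n$, or $\ell>5$ for exceptional groups), every irreducible $\sigma$ belongs to $\LS^\circ$. Indeed, its centralizer is smooth by \cite{BMRT} and has no nontrivial unipotent element by the Borel--Tits theorem. Moreover $\gch\simeq\gch^*$, so $H^2(X,\gch_\sigma)$ is dual to $H^0(X,\gch_\sigma)=0$.

If $G$ is adjoint, then in \emph{every} characteristic all Zariski dense $\sigma$ belong to $\LS^\circ$: the centralizer is the center of $\Gch$, and $\gch^*$ has no invariants.
\end{example}

Theorem \ref{thm:A} yields the geometric Langlands correspondence in its original form, with coefficients in any field.

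\begin{cor}\label{cor:eigen}
Let $k$ be an algebraically closed field and let $\sigma\in\LS^\circ(k)$ have centralizer $\Gamma$.
\begin{enumerate}
\item The Whittaker functional is an equivalence from the DG category of Hecke eigensheaves with eigenvalue $\sigma$ to $\on{Vect}_k$. The eigensheaf $\Aut_\sigma$ that corresponds to $k$ is a cuspidal constructible perverse sheaf.
\item We have $\Aut_\sigma\simeq\bigoplus_\rho F_\rho^{\oplus\dim\rho}$, where $\rho$ runs over the irreducible representations of $\Gamma$ and the $F_\rho$ are pairwise non-isomorphic simple perverse sheaves. If $\Gamma$ is the center of $\Gch$, then $\Aut_\sigma$ is simple on each connected component of $\Bun_G$.
\item Any lift of $\sigma$ to a discrete valuation ring has a flat perverse eigensheaf whose reduction is $\Aut_\sigma$. In particular, $\Aut_\sigma$ has the same characteristic cycle as the eigensheaves of its lifts to characteristic zero.
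\end{enumerate}
\end{cor}

\begin{rem}
We do not treat reducible local systems, so Theorem \ref{thm:A} is the cuspidal part of the integral conjecture and not the whole of it. The theorem in characteristic zero is an input of our proof.
\end{rem}

\ssec{Relation with earlier work}

\sssec{}
For $GL_n$ and coefficients of characteristic $\ell\neq2$, eigensheaves were constructed by Gaitsgory in his work on de Jong's conjecture \cite{deJong}, following \cite{FGV2,vanishing}. For general $G$, Nadler and Yun \cite{NY} attached local systems to automorphic sheaves with coefficients in any field. We know of no published result in the other direction for general $G$ in positive characteristic, and in particular of no uniqueness statement.

\sssec{}
In characteristic zero, Beraldo \cite{Ram} proved the geometric Ramanujan conjecture: cuspidal objects are tempered. F\ae rgeman and Raskin \cite{FR} then showed that tempered objects are generated by the Whittaker object under Hecke functors. Objects with irreducible parameter are cuspidal for any $\La$ (Proposition \ref{prop:cusp}), so Theorem \ref{thm:A} contains an integral form of these two results over $\LS^\circ$.

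The geometric observation behind \cite{Ram} is that the Hecke stack is ind-affine over $\Bun_G\times\Bun_G$. This fact does not involve the coefficients, and it is the source of our main estimates.

\ssec{Finiteness and Serre duality}

\sssec{}
We do not construct the equivalence by hand. We show instead that the Hom spaces between suitable generators of $\cC_\ZZ$ are connective and self-dual, and so have no torsion. They are then determined by characteristic zero. A similar use of self-duality appears in the fourth paper of \cite{GLC}.

\sssec{}
The generators are the objects $P_\xi$ that corepresent microstalks. For $F,F'\in\cC_\ZZ$, the Hecke action yields a quasi-coherent sheaf $\uHom(F,F')$ on $\LS^\circ$. Set $d:=\dim\Bun_G$, so that $\LS^\circ$ has relative dimension $2d$ over $\ZZ$.

\begin{mainthm}\label{thm:B}
Let $P$ and $P'$ be compact objects of $\cC_\ZZ$.
\begin{enumerate}
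\item The complex $\uHom(P,P')$ on $\LS^\circ$ is perfect.
\item Let $k=\overline\FF_\ell$ and $\sigma\in\LS^\circ(k)$. For $F\in\cC_k$ of the form $\cG\otimes P'$, with $\cG$ a perfect complex supported at $\sigma$, there is an isomorphism
$$\Hom(F,P_\xi)\simeq\Hom(P_\xi,F)^\vee[-2d],$$
natural in $F$.
\end{enumerate}
\end{mainthm}

In characteristic zero, duality statements of this kind are the subject of \cite{AGKRRV2}. The main difficulty in Theorem \ref{thm:B} is that the $P_\xi$ are defined abstractly: a priori, they are not even bounded below.

\ssec{The vanishing theorem}

\sssec{}
We will control the $P_\xi$ by means of an explicit variant of Beilinson's spectral projector \cite{AGKRRV1}. It is built from Hecke functors integrated over the symmetric powers of $X$.

Fix two distinct points $x,y\in X$. Let $G$ be any connected reductive group, $V$ a representation of $\Gch$ on a finite free $\ZZ$-module, and $E$ a local system of finite free $\La$-modules on $X-\{x,y\}$. Consider the functor
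$$\sK_1:F\longmapsto R\Gamma\big(X,\,H_V(F)\otimes j_{y!}j_{x*}E^*\big)[1]$$
on the category of \emph{all} sheaves on $\Bun_G$. On the spectral side, it corresponds to a vector bundle of rank $2g\cdot\rk V\cdot\rk E$. In Section \ref{sec:sym} we define its exterior powers $\sK_n$.

\begin{mainthm}\label{thm:C}
For any noetherian ring $\La$, we have $\sK_n=0$ whenever $n>2g\cdot\rk V\cdot\rk E$.
\end{mainthm}

\sssec{}
This is a relative of the vanishing conjecture of \cite{FGV2}. As in \cite{vanishing,deJong}, the plan is to prove that a certain complex is perverse and then to change the coefficients. In our case, perversity comes from the affineness of the Hecke stack and from the comparison of the $!$- and $*$-diagonals of $\Bun_G$ made in \cite{strange}.

\ssec{Structure of the paper}

Section \ref{sec:back} collects background on nilpotent sheaves and Hecke functors. Section \ref{sec:cusp} deals with cuspidality, and Section \ref{sec:sym} introduces our kernels on symmetric powers. In Section \ref{sec:proofs} we deduce Theorem \ref{thm:A} from Theorem \ref{thm:B}, then Theorem \ref{thm:B} from Theorem \ref{thm:C}, and finally we prove Theorem \ref{thm:C}.

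\ssec{Notations}

All functors are derived and our conventions are cohomological. Sheaves are taken in the classical topology. We use the microlocal theory of \cite{KS}, which extends to unbounded complexes by \cite{RS}.

A complex is \emph{weakly constructible} if, on each chart of finite type, its cohomology sheaves are locally constant along an algebraic stratification. It is \emph{constructible} if moreover its stalks are perfect. The t-structure is the perverse one, unless we use the word ``ordinary''. We often use Artin's theorem: for an affine morphism $f$, the functor $f_!$ is left t-exact and, over a field, $f_*$ is right t-exact.

\section{Nilpotent sheaves and Hecke functors}\label{sec:back}

\ssec{Microstalks}\label{ssec:micro}

For the standard facts of this subsection, see \cite[\S10.3]{KS}, \cite{NT} and \cite[Appendix G]{AGKRRV1}.

\sssec{}
Since $\Nilp$ is a conic algebraic Lagrangian, the objects of $\cC_\La$ are weakly constructible for a fixed stratification. The category $\cC_\La$ is closed under limits, colimits and truncations, and its heart is closed under subquotients. We have $\cC_\La=\cC_\ZZ\otimes\La$, and the analogous category on $\Bun_G\times\Bun_G$ is $\cC_\La\otimes_\La\cC_\La$. We denote by $\iota^L$ the left adjoint to the inclusion of nilpotent sheaves into all sheaves.

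\sssec{}
A smooth point $\xi$ of $\Nilp$, lifted to a chart, gives a \emph{microstalk} functor $\phi_\xi$ from $\cC_\La$ to complexes of $\La$-modules. These functors are continuous, t-exact and jointly conservative. One has $\phi_\xi=\Hom(\tau_\xi,-)$, where $\tau_\xi$ is the $!$-pushforward of a compactly supported $\mathbb R$-constructible sheaf on the chart.

The objects $P_\xi:=\iota^L\tau_\xi$ are thus connective compact generators of $\cC_\La$, and each complex $\Hom(P_\xi,P_{\xi'})$ is connective. Another family of compact generators is given by $P_b:=\iota^L(b_!\La)$, for the points $b:\on{pt}\to\Bun_G$.

\sssec{}
Set $\langle F,F'\rangle:=\Gamma_c(\Bun_G,F\otimes F')$. Over a field, microstalks commute with Verdier duality, and for nilpotent $F$ we have
\begin{equation}\label{eq:pairing}
\langle\tau_\xi,F\rangle\simeq\langle P_\xi,F\rangle\simeq\phi_\xi(F).
\end{equation}

\ssec{The spectral action}\label{ssec:spectral}

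\sssec{}
We use the geometric Satake equivalence with coefficients in a ring \cite{MV}. Write $\IC_V$ for the sheaf attached to a representation $V$, write $H_V$ for the Hecke functor at a moving point, and $T_V$ for its restriction to $x$.

By \cite{NY}, Hecke functors preserve $\cC_\ZZ$ and are locally constant along $X$ on it. Hence $\cC_\ZZ$ is a module for the topological chiral homology
$$\cQ:=\int_X\Rep(\Gch).$$
Here $\Rep(\Gch)$ is the ind-completion of the bounded derived category of finitely generated representations. We denote the action by $\otimes$.

The standard cell decomposition of $X$ identifies $\cQ$ with the category of modules over $\cO(\Gch^{2g})\otimes_{\cO(\Gch)}\ZZ$ in $\Rep(\Gch)$; compare \cite[\S X.3]{FS}. So $\cQ$ is rigid, and its compact objects form the thick subcategory generated by the objects $V\otimes\cO$, which act by $T_V$. We define $\uHom(F,F')\in\cQ$ by
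$$\Hom(\cG,\uHom(F,F'))=\Hom(\cG\otimes F,F').$$

\sssec{}
An invariant function $s\in\cO(\Gch^{2g})^{\Gch}$ acts on every object of $\cC_\La$ by an \emph{excursion operator}. Put $\LS_s:=\LS\cap\{s\neq0\}$. We call $s$ \emph{admissible} if:
\begin{itemize}
\item it vanishes on $\check P^{2g}$ for every proper parabolic $\check P$;
\item all points of $\{s\neq0\}\subseteq\Gch^{2g}$ have linearly reductive stabilizers;
\item $\LS_s\subseteq\LS^\circ$.
\end{itemize}
Irreducible tuples are the stable points of $\Gch^{2g}$ in the sense of invariant theory \cite{Richardson}, and linear reductivity of the stabilizers is an open condition on them \cite{AOV}. By geometric reductivity \cite{Seshadri}, the substacks $\LS_s$ with $s$ admissible cover $\LS^\circ$.

\sssec{}
For $s$ admissible, $\{s\ne0\}/\Gch$ is a tame stack with finite diagonal and affine coarse space, so its functor of global sections is exact \cite{AOV}. Thus the objects $V\otimes\cO$ are compact generators of its category of quasi-coherent sheaves, and it follows that
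$$\cQ[s^{-1}]\simeq\QCoh(\LS_s).$$
The categories $\cC_\La[s^{-1}]$ glue to the category $\cC_\La^\circ$ of the introduction. All our theorems are local, so we may always work with one admissible $s$.

For a $\La$-point $\sigma$ of $\LS_s$, let $\delta_\sigma\in\cQ\otimes\La$ be the direct image of $\La$ along $\sigma:\Spec\La\to\LS_{s,\La}$. It is a commutative algebra. \emph{Hecke eigensheaves} with eigenvalue $\sigma$ are, by definition, the $\delta_\sigma$-modules in $\cC_\La$.

\begin{lem}\label{lem:delta}
If $\La$ is regular and noetherian, then $\delta_\sigma$ is compact in $\cQ\otimes\La$.
\end{lem}

\begin{proof}
The map $\sigma$ is finite and its target is regular, so $\delta_\sigma$ is compact in $\cQ[s^{-1}]\otimes\La$. By Thomason's localization theorem, it is a retract of $\cG[s^{-1}]$ for some compact $\cG\in\cQ\otimes\La$. The operator $s-s(\sigma)$ acts by zero on $\delta_\sigma$, and $s$ is invertible on the cone of this operator. Hence $\delta_\sigma$ is a retract of the compact object $\cG\otimes\on{cone}(s-s(\sigma))$.
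\end{proof}

\ssec{A criterion for nilpotence}

The following converse to the theorem of Nadler and Yun is due to \cite[\S18 and \S20]{AGKRRV1}. We recall the argument, to make clear that the coefficients play no role in it.

\begin{prop}\label{prop:criterion}
There is a finite direct sum $V$ of Weyl modules with the following property. Let $F$ be a sheaf on $\Bun_G\times\cY$, with $\cY$ a smooth stack, and suppose that $H_V(F)$ is locally constant along some disc $D\subset X$. Then the singular support of $F$ lies in $\Nilp\times T^*\cY$.
\end{prop}

\begin{proof}
For each standard Levi subgroup $M$, choose finitely many coweights that span the center of $\on{Lie}M$ and have centralizer exactly $M$. Let $V$ be the sum of the Weyl modules with extremal weights $\pm\lambda$, for all the chosen $\lambda$.

Suppose that a non-nilpotent Higgs field $\varphi$ on a bundle $\mathcal E$ occurs in the singular support of $F$. Choose $x'\in D$ such that $\varphi(x')$ is not nilpotent, and let $M$ be the centralizer of its semisimple part. Near $x'$, the pair $(\mathcal E,\varphi)$ comes from an $M$-Higgs bundle. One of the chosen coweights satisfies $\langle\lambda,\varphi(x')\rangle\neq0$. Let $(\mathcal E',\varphi')$ be the modification of $(\mathcal E,\varphi)$ at $x'$ by $t^\lambda$.

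Since $\on{ad}\varphi(x')$ is invertible on $\mathfrak g/\mathfrak m$, this modification is a reduced isolated point in the fiber of the cotangent Hecke correspondence over $(\mathcal E',\varphi')$. It lies in the open Schubert cell, where the Satake sheaf is constant of rank one. Hence, microlocally at the covector $(\varphi',\pm\langle\lambda,\varphi(x')\rangle)$, the sheaf $H_V(F)$ has a direct summand obtained from $F$ by a quantized contact transformation \cite[\S6.1, \S7.2]{KS}. This summand is nonzero, and the covector has a nonzero component along $X$. This is a contradiction.
\end{proof}

\ssec{The Whittaker sheaf}

\sssec{}
Fix a square root of the canonical bundle $\omega$. For a dominant coweight $\lambda$, let $\Bun_N^\lambda$ be the stack of $B$-bundles with induced $T$-bundle $\omega^\rho(-\lambda x)$. It has a map $p_\lambda$ to $\Bun_G$ and a Whittaker function $\psi_\lambda:\Bun_N^\lambda\to\mathbb A^1$.

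Let $\Phi$ be the t-exact functor of vanishing cycles at $0$, defined on $\Gm$-equivariant complexes on $\mathbb A^1$. It replaces integration against the exponential sheaf. Set
$$c_\lambda(F):=\Phi\big(\psi_{\lambda!}\,p_\lambda^*F\big)[\dim\Bun_N^\lambda-d].$$

Let $\phi$ be the microstalk at the point where the Kostant section meets $\Nilp$, and let $W$ be the corresponding generator of $\cC_\ZZ$. Nadler and Taylor \cite{NT} prove, in Verdier dual form, that $c_0\simeq\phi$ on $\cC_k$ for every field $k$. We will use the following consequence of the Betti form of the main theorem of \cite{GLC}.

\begin{thm}[\cite{GLC}]\label{thm:GLC}
For $s$ admissible, the functor $\cG\mapsto\cG\otimes W$ is an equivalence $\QCoh(\LS_{s,\QQ})\to\cC_\QQ[s^{-1}]$.
\end{thm}

\sssec{}
In characteristic zero, the functors $\phi\circ T_V$ are t-exact \cite{FR}. We need a modular substitute. Denote by $\Delta_\lambda$ and $\nabla_\lambda$ the Weyl and dual Weyl modules. Call $\lambda$ \emph{deep} if $\langle\alpha,\lambda\rangle>2g-2$ for all simple roots $\alpha$ of $G$.

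\begin{prop}\label{prop:exact}
Let $k=\overline\FF_\ell$ and let $\lambda$ be deep. On $\cC_k$, the functor $\phi\circ T_{\Delta_\lambda}$ is left t-exact and the functor $\phi\circ T_{\nabla_\lambda}$ is right t-exact.
\end{prop}

\begin{proof}
The two claims are exchanged by Verdier duality. As $\lambda$ is deep, $\Bun_N^\lambda$ is an affine space. Pullback along a map of smooth stacks, shifted by the relative dimension, is left t-exact. So $c_\lambda$ is left t-exact by Artin's theorem. It remains to show that $c_0\circ T_{\Delta_\lambda}\simeq c_\lambda$, possibly after replacing $\lambda$ with $-w_0\lambda$ on one side, depending on conventions.

Stratify the Hecke stack over $\Bun_N^0$ by semi-infinite orbits $S_\mu$, as in \cite{FGV1}. By the Thom--Sebastiani formula, $c_0\circ T_V$ acquires a filtration with graded pieces $c_\mu\otimes K_\mu(V)$, for $\mu$ dominant. Here $K_\mu(V)$ is, up to shift, $\Phi$ applied to the direct image of $\IC_V|_{S_\mu}$ under the Whittaker character. For $V=\Delta_\lambda$, the extremal stratum contributes exactly $c_\lambda$, because $\dim\Bun_N^\lambda-\dim\Bun_N^0=\langle2\rho,\lambda\rangle$. We must see that $K_\mu(\Delta_\lambda)=0$ for $\mu\neq\lambda$.

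By $\Gm$-equivariance, this can be checked over $\overline\FF_p$ for large $p$, with $\Phi$ replaced by integration against the Artin--Schreier sheaf. There it says that the Whittaker averaging of $\IC_{\Delta_\lambda}$ is $!$-extended from $S_\lambda$. Now \cite[Theorem 3.9]{BGMRR}, applied to the adjoint group, states that the Iwahori--Whittaker averaging of $\IC_{\Delta_\lambda}$ is the standard object attached to $\lambda+\rho$. After conjugation by $t^{-\rho}$, Whittaker averaging factors through Iwahori--Whittaker averaging, and the Iwahori orbit that carries this standard object lies in $S_\lambda$. The claim follows.
\end{proof}

\section{Cuspidal objects}\label{sec:cusp}

In this section $G$ is reductive, except in Proposition \ref{prop:cusp}.

\ssec{Constant terms}

\sssec{}
For a maximal parabolic $P$ with Levi quotient $M$, consider the diagram $\Bun_G\xleftarrow{p}\Bun_P\xrightarrow{q}\Bun_M$ and the adjoint functors $\CT_!=q_!p^*$ and $\Eis_*=p_*q^!$. We normalize them up to shift only. A sheaf is \emph{cuspidal} if it is killed by all the functors $\CT_!$.

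\sssec{}\label{sssec:CTHecke}
Let $\cK$ be an equivariant kernel on the affine Grassmannian over a family of divisors of $X$, and let $H_\cK$ be the associated Hecke functor. A $P$-reduction of a bundle induces one of any modification. Stratifying by the change of degree, we obtain a finite filtration on $\CT_!\circ H_\cK$, natural in $\cK$ and compatible with fusion. Up to shifts, its associated graded is
$$H_{\on{res}\cK}\circ\CT_!,$$
where $\on{res}$ is hyperbolic restriction to the affine Grassmannian of $M$. Under the Satake equivalence, $\on{res}$ is restriction from $\Gch$ to $\check M$.

\begin{lem}\label{lem:CTnilp}
The functor $\CT_!$ preserves nilpotent singular support.
\end{lem}

\begin{proof}
After adding a level structure, $\CT_!$ becomes hyperbolic restriction for a $\Gm$-action on a smooth scheme \cite{DG}. By Braden's theorem \cite{Braden}, it has both a $(!,*)$ and a $(*,!)$ description. Hence it commutes with vanishing cycles for $\Gm$-invariant functions; see also \cite{Richarz}.

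A function on the fixed locus extends locally to an invariant function. If its differential is a non-nilpotent $M$-Higgs field, then the differential of the extension is the same Higgs field viewed in $\mathfrak g$. So the vanishing cycles of a nilpotent sheaf are zero near that point, and so is their hyperbolic restriction.
\end{proof}

\begin{prop}\label{prop:cusp}
Let $G$ be semisimple. There is a quasi-compact open $U\subset\Bun_G$ with the following property. If an admissible $s$ acts invertibly on $F\in\cC_\La$, then $F$ is cuspidal and is $!$-extended from $U$.
\end{prop}

\begin{proof}
Write $s(g_1,\dots,g_{2g})=\langle v^*,(1,g_1,\dots,g_{2g})v\rangle$, where $v$ and $v^*$ are a vector and a covector in a representation of $\Gch^{2g+1}$, both invariant under the diagonal. The excursion operator of $s$ is the composition of the map given by $v$, a monodromy operator, and the map given by $v^*$.

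Apply $\CT_!$ and consider the filtration of Section \ref{sssec:CTHecke}. Its graded pieces are locally constant along $X^{2g+1}$, by Lemma \ref{lem:CTnilp} and \cite{NY}. So all three maps respect the filtration. The source and target of the composition sit in filtration degree zero. Therefore $s$ acts on $\CT_!F$ as the excursion operator for $M$ attached to $s|_{\check M^{2g}}=0$. Hence $\CT_!F=0$.

Now let $\mathcal E$ be a bundle whose Harder--Narasimhan coweight $\nu$ satisfies $\langle\alpha,\nu\rangle>2g-2$ for some simple root $\alpha$. For the corresponding maximal parabolic, the fiber of $q$ through the canonical reduction of $\mathcal E$ is the classifying stack of a unipotent group. So the stalk of $F$ at $\mathcal E$ is a shifted stalk of $\CT_!F$, and it vanishes. The remaining bundles form a bounded family.
\end{proof}

\ssec{The diagonal}

\sssec{}
Let $Z^\circ$ be the connected center of $G$, and let
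$$\Delta':\Bun_G\times BZ^\circ\to\Bun_G\times\Bun_G$$
send $(\mathcal E,\mathcal T)$ to $(\mathcal E,\mathcal E\cdot\mathcal T)$. For semisimple $G$, this is the diagonal $\Delta$. The next result is due to Gaitsgory \cite{strange} in the setting of D-modules.

\begin{prop}\label{prop:diag}
The cone of $\Delta'_!\La\to\Delta'_*\La$ has a filtration, finite over any quasi-compact open, whose graded pieces have the form $(\Eis_*\boxtimes\id)(\cG)$ for various maximal parabolics.
\end{prop}

\begin{proof}
We use the Drinfeld--Lafforgue--Vinberg compactification $\overline{\Bun}_G$; see \cite{strange,Schieder,FKM}. It is proper over $\Bun_G\times\Bun_G$ and contains $\Bun_G\times BZ(G)$ as an open substack. Let $j$ be this open embedding and let $\mathcal L$ be the direct image of $\La$ along the finite \'etale map $\Bun_G\times BZ^\circ\to\Bun_G\times BZ(G)$. Our cone is the direct image of the cone of $j_!\mathcal L\to j_*\mathcal L$.

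The boundary has a stratification whose strata have the form $\Bun_P\times_{\Bun_M}\cY$, with $P$ a proper parabolic. The maps to the two copies of $\Bun_G$ factor through $\Bun_P$ and through $\cY$, respectively. Filter the cone by the $*$-extensions of its $!$-restrictions to the strata. It suffices to show that each $!$-restriction is pulled back from $\cY$. Indeed, base change then puts its direct image in the required form, and Eisenstein series from any proper parabolic factor through a maximal one.

Fix a point of a stratum, and a point of $X$ outside its defect locus. On a small disc around the latter, a nearby point of $\overline{\Bun}_G$ amounts to a torsor under a smooth group scheme that degenerates $G$ to $P\times_MP^-$. Regluing this torsor along the boundary circle of the disc gives local flows on a smooth cover of $\overline{\Bun}_G$. These flows preserve the open part, the local system $\mathcal L$ and the strata. Those that come from loops in the unipotent radical of $P$ span the tangent spaces to the fibers of $\Bun_P\to\Bun_M$. So the $!$-restriction is locally constant along these fibers. They are quotients of affine spaces by unipotent groups, and the claim follows.
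\end{proof}

\section{Hecke functors over symmetric powers}\label{sec:sym}

Here $G$ is reductive and $\La$ is noetherian. Let $V$ and $E$ be as in Theorem \ref{thm:C}.

\ssec{The kernels}

\sssec{}
Consider equivariant sheaves on the affine Grassmannian over a base $Y\to X^{(n)}$. The sum of the weight functors of \cite{MV} takes them to sheaves on $Y$. This \emph{fiber functor} is conservative and t-exact. It turns convolution into tensor product and, by Braden's theorem, it commutes with all pullbacks and pushforwards in $Y$. It is also exact and faithful on the abelian category of fiberwise perverse sheaves, with values in ordinary sheaves on $Y$.

\sssec{}\label{sssec:Nn}
Let $\cN:=\IC_V\otimes E^*$. Push the $n$-fold fusion product of $\cN$ forward along $X^n\to X^{(n)}$, and let $\cN^{(n)}$ be the subobject of $S_n$-invariants in the abelian category of fiberwise perverse sheaves. It is defined over the divisors supported where $E$ is defined.

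Choose locally a basis of $V\otimes E^*$, with $m$ elements. The fiber functor then takes $\cN^{(n)}$ to the direct sum of the direct images of the constant sheaves along the finite maps
$$X^{(n_1)}\times\dots\times X^{(n_m)}\to X^{(n)},\qquad n_1+\dots+n_m=n.$$
The sources of these maps are smooth, so we obtain the following properties.
\begin{enumerate}
\item The formation of $\cN^{(n)}$ commutes with change of coefficients. The complex $\cN^{(n)}[n]$ is perverse, and its Verdier dual is a kernel of the same type.
\item The $!$-restriction of $\cN^{(n)}[2n]$ to the divisor $nx'$ is $\Sym^n(\cN_{x'})$, and the analogous factorized formula holds at any divisor.
\item The shuffle products, given by the trace maps for addition of divisors, make $\bigoplus_n\cN^{(n)}[2n]$ a commutative algebra. On $!$-restrictions, they induce the product of $\Sym(\cN)$.
\end{enumerate}

\ssec{The functors}

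\sssec{}
Extend $\cN^{(n)}[n]$ to the whole of $X^{(n)}$, using the $*$-extension across the divisors that contain $x$ and the $!$-extension across those that contain $y$. The two extensions commute by factorization. Both are along affine open embeddings, so the resulting kernel $\cK_n$ is perverse.

We define $\sK_n$ to be the Hecke functor with kernel $\cK_n$, integrated over $X^{(n)}$. It acts on sheaves on $\Bun_G\times\cY$ for any $\cY$, always in the first variable. Its left adjoint is given by the Verdier dual kernel, so it is a functor of the same type, with the roles of $x$ and $y$ exchanged.

\sssec{}
Now suppose that $E$ is defined on all of $X$. Let $\sS_n$ be the Hecke functor with kernel $\cN^{(n)}[2n]$, integrated with compact supports over $(X-y)^{(n)}$. Stratify by the multiplicity of $x$ and use property (2) above. We find that
\begin{equation}\label{eq:filt}
\text{$\sS_n$ has a filtration with graded pieces }\ T_{\Sym^{n-i}(V\otimes E_x^*)}\circ\sK_i[i],\qquad 0\leq i\leq n.
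\end{equation}

\sssec{}\label{sssec:chiral}
By properties (2) and (3), the functor $\bigoplus_n\sS_n$ is the one attached to the chiral homology of the commutative algebra $\Sym(\cN)$ over $X-y$: the natural map of kernels is an isomorphism on $!$-restrictions. This has two consequences.
\begin{itemize}
\item Over $X-y$, there are multiplication maps $H_{\Sym^a(V\otimes E^*)}\circ\sS_n\to\sS_{n+a}\boxtimes\La_{X-y}$, compatible with the product of the symmetric algebra.
\item On $\cC_\La$, the functor $\sS_n$ is the action of a compact object $\cS_n\in\cQ\otimes\La$. The fiber of $\cS_n$ at a local system $\sigma$ is
$$\cS_n(\sigma)=\Gamma_c\big((X-y)^{(n)},(V_\sigma\otimes E^*)^{(n)}\big)[2n].$$
\end{itemize}
As with $\sK_n$, the left and right adjoints of $\sS_n$ are given by the Verdier dual kernel. They preserve $\cC_\La$, on which they act by $\cS_n^\vee$. In particular, $\sS_n$ commutes with $\iota^L$.

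\section{Proofs}\label{sec:proofs}

We establish the implications
$$\text{Theorem \ref{thm:C}}\implies\text{Theorem \ref{thm:B}}\implies\text{Theorem \ref{thm:A}},$$
starting from the right, and then prove Theorem \ref{thm:C}.

\ssec{First reduction step}

Assume Theorem \ref{thm:B} and fix an admissible $s$. By base change, it suffices to prove Theorem \ref{thm:A} for $\La=\ZZ$, over $\LS_s$.

\sssec{}
Consider the perfect complexes
$$M_\xi:=\uHom(W,P_\xi),\qquad M'_\xi:=\uHom(P_\xi,W),\qquad A:=\uHom(W,W)$$
on $\LS_s$. The last one is a special case of the first two. Composition gives a pairing $M'_\xi\otimes M_\xi\to A$.

\begin{lem}\label{lem:conn}
Let $k=\overline\FF_\ell$. The fibers of $M_\xi$ and $M'_\xi$ at any $\sigma\in\LS_s(k)$ are connective.
\end{lem}

\begin{proof}
We work over $k$. Choose a representation $V'$ of $\Gch$ whose restriction to the centralizer of $\sigma$ contains every irreducible representation. Then $V_1:=\nabla_\lambda\otimes V'$ has the same property. Global sections are exact, so $\Gamma(\LS_{s,k},V_1\otimes\mathcal H)\ne0$ for every coherent sheaf $\mathcal H$ whose support contains $\sigma$. It therefore suffices to show that $\Hom(W,T_{V_1}P_\xi)$ and $\Hom(P_\xi,T_{V_1}W)$ are connective.

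Take $\lambda$ very dominant. By Kempf's vanishing theorem, $V_1$ has a filtration by modules $\nabla_\mu$ with $\mu$ deep, and $V_1^*$ has a filtration by deep Weyl modules. By Proposition \ref{prop:exact}, $\phi\circ T_{V_1}$ is right t-exact, which settles the first complex. By the same proposition, $\Hom(T_{V_1}W,-)=\phi\circ T_{V_1^*}$ is left t-exact. So $T_{V_1}W$ is connective, which settles the second.
\end{proof}

\begin{lem}\label{lem:perfect}
The unit $\cO\to A$ is an isomorphism. The complexes $M_\xi$ and $M'_\xi$ are vector bundles, and their pairing is perfect.
\end{lem}

\begin{proof}
Let $\sigma\in\LS_s(k)$ with $k=\overline\FF_\ell$, and write $\delta=\delta_\sigma$. Consider the eigensheaves $\mathcal W:=\delta\otimes W$ and $\mathcal P:=\delta\otimes P_\xi$. The fibers of $M_\xi$ and $M'_\xi$ at $\sigma$ are $\Hom_\delta(\mathcal W,\mathcal P)$ and $\Hom_\delta(\mathcal P,\mathcal W)$.

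The forgetful functor from $\delta$-modules has left adjoint $\delta\otimes-$. By Grothendieck duality, its right adjoint is $\delta\otimes-[-2d]$. So Theorem \ref{thm:B}(2), applied to the generator $W$, gives an isomorphism
\begin{equation}\label{eq:CY}
\Hom_\delta(\mathcal P,\mathcal W)\simeq\Hom_\delta(\mathcal W,\mathcal P)^\vee,
\end{equation}
natural in the $\delta$-module $\mathcal P$. By Lemma \ref{lem:conn}, both Hom complexes are connective, and hence both sit in degree zero. This holds at all closed points, so $M_\xi$, $M'_\xi$ and $A$ are vector bundles.

The stack $\LS_s$ is flat over $\ZZ$, so Theorem \ref{thm:GLC} shows that $A$ has rank one. An algebra that is a line bundle is equal to $\cO$. In particular, $\Hom_\delta(\mathcal W,\mathcal W)=k$.

By the Yoneda lemma, \eqref{eq:CY} is given by composition followed by a linear form on $\Hom_\delta(\mathcal W,\mathcal W)=k$. Hence the composition pairing is perfect on each fiber.
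\end{proof}

\sssec{}
Since $A=\cO$, the functor $\cG\mapsto\cG\otimes W$ is fully faithful. The perfect pairing provides a left inverse to the evaluation map $M_\xi\otimes W\to P_\xi$. So in $\cC_\ZZ[s^{-1}]$ we have
$$P_\xi\simeq(M_\xi\otimes W)\oplus P''_\xi,$$
and $P''_\xi\otimes\QQ=0$ by Theorem \ref{thm:GLC}. The endomorphism complex of $P''_\xi$ is then a torsion direct summand of
$$N:=\Hom(P_\xi,P_\xi)[s^{-1}].$$
The following lemma shows that $P''_\xi=0$. As the $P_\xi$ generate, this completes the proof of Theorem \ref{thm:A}.

\begin{lem}
The cohomology of $N$ is torsion-free.
\end{lem}

\begin{proof}
The complex $N$ is connective. By Theorem \ref{thm:B}(1), its cohomology is finitely generated over $\Gamma(\LS_s,\cO)$. It suffices to show that $N\otimes k$ sits in degree zero for each $k=\overline\FF_\ell$.

The coarse space of $\LS_{s,k}$ has dimension $2d$. Choose a system of parameters at the image of a closed point $\sigma$, and let $\kappa$ be the direct summand supported at $\sigma$ of the corresponding Koszul complex. Then $\kappa^\vee\simeq\kappa[-2d]$. By Theorem \ref{thm:B}(2),
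$$\Hom(P_\xi,\kappa\otimes P_\xi)^\vee\simeq\Hom(\kappa\otimes P_\xi,P_\xi)[2d]\simeq\Hom(P_\xi,\kappa\otimes P_\xi).$$
The last complex is the Koszul complex of the localization of $N\otimes k$ at $\sigma$. It is connective and self-dual, so it sits in degree zero. By Nakayama's lemma, so does the localization of $N\otimes k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
We have
$$\phi_\xi(\cG\otimes W)=\Gamma(\LS_s,M'_\xi\otimes\cG),$$
and $M'_\xi$ is a vector bundle. So the equivalence is t-exact over each $\LS_s$. For any $\La$-point $\sigma$, the object $\Aut_\sigma=\delta_\sigma\otimes W$ has microstalks $M'_\xi|_\sigma$, which are finite projective and compatible with base change. Together with Proposition \ref{prop:cusp}, this gives (1) and (3).

For (2), note that $\delta_\sigma$ is the regular representation of $\Gamma$, placed on the residual gerbe of $\sigma$. On any perverse subobject of $\Aut_\sigma$, the operator $s$ acts by the scalar $s(\sigma)$. So these subobjects lie in $\cC_k[s^{-1}]$, and they correspond to the subsheaves of $\delta_\sigma$. Finally, $T_V$ shifts the connected components of $\Bun_G$ by the central character of $V$. So if $\Gamma$ is the center, there is exactly one $F_\rho$ on each component.
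\end{proof}

\ssec{Second reduction step: the projector}

We now assume Theorem \ref{thm:C}. Let $\La$ be a regular noetherian ring of finite dimension and $\sigma$ a $\La$-point of $\LS_s$.

\sssec{}
Let $V$ be the representation of Proposition \ref{prop:criterion}, let $r$ be its rank, and set $E:=V_\sigma$. Then $\Sym(V\otimes E^*)$ is the algebra of functions on $\Hom(V,E)$. Since $\Gch$ is semisimple, the determinant is an invariant element of degree $r$. Multiplication by the determinant at $x$ gives maps $\sS_n\to\sS_{n+r}$. We set
$$\sS_\infty:=\colim_n\sS_{rn}.$$

\begin{lem}\label{lem:lands}
For any sheaf $Q$ on $\Bun_G\times\cY$, the singular support of $\sS_\infty Q$ lies in $\Nilp\times T^*\cY$. Moreover, $\sS_\infty\Delta_!\La$ is nilpotent in both variables.
\end{lem}

\begin{proof}
Let $D\subset X-y$ be a disc around $x$. The tautological map $V\to E$ and its adjugate have degrees $1$ and $r-1$. By Section \ref{sssec:chiral}, they give maps over $D$:
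$$H_V\sS_nQ\longrightarrow\sS_{n+1}Q\boxtimes E|_D\longrightarrow H_V\sS_{n+r}Q.$$
The composition is multiplication by the determinant at the moving point of $D$. Since $D$ is contractible, this is homotopic to multiplication by the determinant at $x$.

Thus $H_V\sS_\infty Q$ is also the colimit of the middle terms, which are constant along $D$. Now apply Proposition \ref{prop:criterion}.

For $Q=\Delta_!\La$, exchanging the two factors of $\Bun_G$ amounts to inverting Hecke modifications. This replaces $V$ with an isomorphic representation, so the same argument applies in the second variable.
\end{proof}

\begin{lem}\label{lem:bound}
For each representation $V'$ on a finite free module, the constructible complexes $T_{V'}\sS_n\Delta_!\La$ are bounded below uniformly in $n$.
\end{lem}

\begin{proof}
By \eqref{eq:filt} and Theorem \ref{thm:C}, it suffices to bound $T_{V''}\sK_i\Delta_!\La$ uniformly in $V''$, for finitely many $i$. Up to the shift by $d$, this complex is the $!$-pushforward to $\Bun_G\times\Bun_G$ of a perverse sheaf on a bounded part of the Hecke stack over $(X-y)^{(i)}$.

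Such a bounded part is affine over $(X-y)^{(i)}\times\Bun_G\times\Bun_G$. Indeed, isomorphisms with bounded poles form a closed subscheme of a scheme of homomorphisms between vector bundles; compare \cite{Ram}. As $(X-y)^{(i)}$ is affine, Artin's theorem applies.
\end{proof}

\sssec{}\label{sssec:split}
Put $\cS_\infty(\sigma):=\colim_n\cS_{rn}(\sigma)$. Evaluation at the identity of $E$ gives maps $\cS_{rn}(\sigma)\to\La$. They are compatible with the transition maps, since $\det(\id)=1$. Hence the unit $\La\to\cS_\infty(\sigma)$ is split injective.

It follows that, for $P\in\cC_\La$, the object $\delta_\sigma\otimes P$ is a retract of $\delta_\sigma\otimes\sS_\infty P$. Also, since $\sS_\infty$ commutes with $\iota^L$, Lemma \ref{lem:lands} gives
\begin{equation}\label{eq:absorb}
\sS_\infty\iota^LQ\simeq\sS_\infty Q\qquad\text{for $Q=b_!\La$ and for $Q=\Delta_!\La$.}
\end{equation}

\sssec{}
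Constructible complexes are not compact in the category of all sheaves, so we must take some care with the colimit that defines $\sS_\infty$.

\begin{lem}\label{lem:noeth}
Let $Q_0\to Q_1\to\cdots$ be constructible complexes on a stack of finite type. Suppose that their colimit $Q_\infty$ is weakly constructible for an algebraic Whitney stratification $\Sigma$. Then the ind-object $(H^iQ_n)_n$ of ordinary cohomology sheaves is isomorphic to the ind-object formed by the $\Sigma$-constructible subsheaves of $H^iQ_\infty$.
\end{lem}

\begin{proof}
Constructible sheaves form a noetherian abelian category. So the kernels of the maps $H^iQ_n\to H^iQ_m$ stabilize as $m$ grows, and our ind-object is isomorphic to the one formed by the images $I_n\subseteq H^iQ_\infty$. By noetherianity again, every constructible subsheaf of $H^iQ_\infty$ lies in some $I_n$.

It remains to see that $I_n$ lies in a $\Sigma$-constructible subsheaf. We may work on a chart, with connected strata. On a dense Zariski open subset $S'$ of a stratum $S$, the sheaf $I_n$ is a local subsystem of $H^iQ_\infty$. As $\pi_1(S')\to\pi_1(S)$ is onto, it extends to a local subsystem $L_S$ over $S$, with finitely generated stalks. It contains $I_n|_S$, because any germ of $I_n$ extends to nearby points. The stratification is locally trivial along each stratum, so the $L_S$ are stable under generization. They therefore form a subsheaf.
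\end{proof}

\sssec{}\label{sssec:locfin}
Suppose in addition that the $Q_n$ are uniformly bounded below. We record two consequences.

First, consider a functor of the form $\Hom(F\boxtimes\tau_\xi,-)$ with $F$ constructible. It is left t-exact up to a shift, and it commutes with filtered colimits of weakly $\Sigma$-constructible sheaves. So it commutes with the colimit of the $Q_n$.

Second, $Q_\infty$ is \emph{locally finite}: its ordinary cohomology sheaves are unions of $\Sigma$-constructible subsheaves. Locally finite complexes form a thick subcategory. A bounded one is a uniformly bounded filtered colimit of $\Sigma$-constructible complexes, so each of its perverse cohomology sheaves is the union of its constructible subobjects.

\ssec{Second reduction step: finiteness and duality}

\begin{prop}\label{prop:constr}
For every compact $P\in\cC_\La$, the object $\delta_\sigma\otimes P$ is constructible.
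\end{prop}

\begin{proof}
We may assume that $P=P_b$. Put $F:=\delta_\sigma\otimes P_b$. By Lemma \ref{lem:delta}, $F$ is compact, and so it is bounded above. By Section \ref{sssec:split}, it is a retract of $\delta_\sigma\otimes\sS_\infty b_!\La$. By Lemma \ref{lem:delta} again, it lies in the thick subcategory generated by the objects $T_{V'}\sS_\infty b_!\La$.

The latter objects are nilpotent, and they are the restrictions of $T_{V'}\sS_\infty\Delta_!\La$ to $\Bun_G\times\{b\}$. By Lemmas \ref{lem:bound} and \ref{lem:noeth}, they are bounded below and locally finite on each quasi-compact open. So the same holds for $F$.

The operator $s$ acts on $F$ by the unit $s(\sigma)\in\La$, and hence on all subquotients of its perverse cohomology sheaves. By Proposition \ref{prop:cusp}, all these subquotients are $!$-extended from the fixed open $j:U\hookrightarrow\Bun_G$. In particular, $F$ is bounded.

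Let $H$ be a perverse cohomology sheaf of $F$. We claim that $H$ is the union of its constructible subobjects. This holds on $U$ by Section \ref{sssec:locfin}. For a constructible $H'\subseteq H|_U$, take the image of ${}^pH^0(j_!H')\to H$. The quotient of $H$ by the sum of these images vanishes on $U$, so it is zero.

Call an object of $\cC_\La$ \emph{almost compact} if maps out of it commute with filtered colimits that are uniformly bounded below. A constructible object that is $!$-extended from $U$ is almost compact, and so is $F$. The map from $F$ to its top perverse cohomology sheaf must then factor through a constructible subobject. So the top cohomology sheaf is constructible, and the truncation of $F$ below it is again almost compact. We conclude by descending induction.
\end{proof}

\sssec{}
Let $\Spec\La\to\LS_s$ be the $\Gch$-torsor of trivializations at $x$, and let $\sigma$ be the tautological local system. The pullback of $\uHom(P_\xi,P')$ to $\Spec\La$ is $\phi_\xi(\delta_\sigma\otimes P')$, which is perfect by Proposition \ref{prop:constr}. The $P_\xi$ generate, so this proves Theorem \ref{thm:B}(1).

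\sssec{}
We turn to Theorem \ref{thm:B}(2). From now on $\La=k=\overline\FF_\ell$. For $F\in\cC_k$ and a sheaf $\cK$ on $\Bun_G\times\Bun_G$, set
$$h(F,\cK):=\Hom(F\boxtimes\tau_\xi,\cK).$$
Let $u:=\iota^L\Delta_!k$. We have maps
\begin{equation}\label{eq:roof}
h(F,\Delta_*k)\longleftarrow h(F,\Delta_!k)\longrightarrow h(F,u),
\end{equation}
natural in $F$. We will identify the two outer terms and show that both arrows are isomorphisms.

\begin{lem}\label{lem:ends}
We have $h(F,\Delta_*k)\simeq\Hom(P_\xi,F)^\vee[-2d]$ and $h(F,u)\simeq\Hom(F,P_\xi)$.
\end{lem}

\begin{proof}
Since $\Bun_G$ is smooth of dimension $d$, we have
$$h(F,\Delta_*k)=\Hom(F\otimes\tau_\xi,k)=\langle\tau_\xi,F\rangle^\vee[-2d].$$
The first formula now follows from \eqref{eq:pairing}.

Next, $u$ belongs to $\cC_k\otimes\cC_k$, so $h(F,u)=\Hom(F,(\id\otimes\phi_\xi)u)$. By \eqref{eq:pairing}, we have $(\id\otimes\phi_\xi)u=p_{1!}(u\otimes p_2^*P_\xi)$, where $p_1,p_2$ are the projections. For $F'\in\cC_k$,
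$$\Hom\big(p_{1!}(u\otimes p_2^*P_\xi),F'\big)=\Hom\big(u,\mathcal Hom(p_2^*P_\xi,p_1^!F')\big).$$
The inner sheaf is nilpotent in both variables \cite[\S5.4]{KS}. So we may replace $u$ with $\Delta_!k$, and the right side becomes $\Hom(P_\xi,F')$. Thus $(\id\otimes\phi_\xi)u\simeq P_\xi$.
\end{proof}

\sssec{}
The centralizer of $\sigma$ is linearly reductive, so every perfect complex supported at $\sigma$ lies in the thick subcategory generated by $\delta_\sigma$. It is therefore enough to treat $F=\delta_\sigma\otimes P'$. This object is compact. By Propositions \ref{prop:constr} and \ref{prop:cusp}, it is also constructible, cuspidal and $!$-extended from $U$.

Since $F$ is cuspidal, $h(F,-)$ kills all sheaves of the form $(\Eis_*\boxtimes\id)(\cG)$. By Proposition \ref{prop:diag}, the left arrow of \eqref{eq:roof} is an isomorphism.

\sssec{}
Since $F$ is an eigensheaf, the left adjoint of $\sS_n$ sends it to $F\otimes\cS_n(\sigma)^\vee$. Hence
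$$h(F,\sS_n\cK)\simeq h(F,\cK)\otimes\cS_n(\sigma),$$
naturally in $\cK$ and compatibly with the transition maps. We claim that
$$h(F,\sS_\infty\cK)\simeq h(F,\cK)\otimes\cS_\infty(\sigma)$$
for both $\cK=\Delta_!k$ and $\cK=u$.

For $\cK=\Delta_!k$, this follows from Lemmas \ref{lem:lands} and \ref{lem:bound} and from Section \ref{sssec:locfin}. For $\cK=u$, all the terms $\sS_nu$ are nilpotent, and the claim follows from the compactness of $F$.

By \eqref{eq:absorb}, the right arrow of \eqref{eq:roof} becomes an isomorphism after tensoring with the complex of vector spaces $\cS_\infty(\sigma)$. This complex is nonzero by Section \ref{sssec:split}, so the arrow is itself an isomorphism. With Lemma \ref{lem:ends}, this completes the proof of Theorem \ref{thm:B}.

\ssec{Proof of Theorem \ref{thm:C}}

Here $G$ is reductive and $n>2g\cdot\rk V\cdot\rk E$. We argue by induction on the semisimple rank of $G$, for all $V$, $E$ and $\La$ at once.

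\sssec{}
The functor $\sK_n$ is given by the kernel $\sK_n\Delta_!\La$ on $\Bun_G\times\Bun_G$. By the Gysin sequence for the $Z^\circ$-torsor $\Bun_G\to\Bun_G\times BZ^\circ$, the sheaf $\Delta_!\La$ is a finite extension of shifts of $\Delta'_!\La$. So it suffices to prove that
$$\mathcal H_\La:=\sK_n\Delta'_!\La$$
vanishes. This complex is constructible and its formation commutes with change of coefficients. We may therefore assume that $\La$ is a field.

\begin{lem}\label{lem:clean}
The map $\sK_n\Delta'_!\La\to\sK_n\Delta'_*\La$ is an isomorphism.
\end{lem}

\begin{proof}
Let $P$ be a maximal parabolic with Levi quotient $M$. Hyperbolic restriction commutes with fusion, with $S_n$-invariants and with the two extensions. So it takes $\cK_n$ to the analogous kernel for $M$ and $V|_{\check M}$. By Section \ref{sssec:CTHecke} and the induction hypothesis, $\CT_!\circ\sK_n=0$.

The same holds for the left adjoint of $\sK_n$, which is a functor of the same type. Passing to right adjoints gives $\sK_n\circ\Eis_*=0$, also in the presence of a second variable. Now apply Proposition \ref{prop:diag}. Only finitely many graded pieces matter over a given quasi-compact open, since the Hecke correspondence is bounded.
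\end{proof}

\begin{lem}\label{lem:perv}
If $\La$ is a field, then $\mathcal H_\La$ is perverse up to a fixed shift.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the product of $BZ^\circ$ with the support of $\cK_n$ in the Hecke stack, and let $f:\mathcal Z\to\Bun_G\times\Bun_G$ be the map induced by $\Delta'$. Up to a common shift, the two complexes of Lemma \ref{lem:clean} are $f_!\cK_n$ and $f_*\cK_n$, with $\cK_n$ now viewed as a perverse sheaf on $\mathcal Z$.

The stack $\mathcal Z$ is affine over $X^{(n)}\times\Bun_G\times\Bun_G$: its fibers are the quotients by $Z^\circ$ of the affine schemes that appear in the proof of Lemma \ref{lem:bound}. So $f$ is affine on the part of $\mathcal Z$ lying over $(X-y)^{(n)}$, and also on the part lying over $(X-x)^{(n)}$.

The sheaf $\cK_n$ is $!$-extended from the first part and $*$-extended from the second. By Artin's theorem, $f_!\cK_n$ is coconnective and $f_*\cK_n$ is connective. They agree by Lemma \ref{lem:clean}.
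\end{proof}

\sssec{}
Suppose that $\La$ has characteristic zero. The local system $E$ is defined over a finitely generated subfield, so we may take $\La=\mathbb C$ and pass to D-modules by the Riemann--Hilbert correspondence.

By Gaitsgory's generalized vanishing theorem \cite[\S4.5]{Outline}, the Hecke action on \emph{all} D-modules on $\Bun_G$ factors through quasi-coherent sheaves on the stack of de Rham $\Gch$-local systems. The functor $\sK_1$ acts by the complex whose fiber at $\sigma$ is
$$R\Gamma(X,V_\sigma\otimes j_{y!}j_{x*}E^*)[1].$$
The $!$-extension at $y$ and the $*$-extension at $x$ kill the cohomology outside degree zero. So this complex is a vector bundle $\mathcal J$, of rank $2g\cdot\rk V\cdot\rk E$ by the Euler characteristic formula.

In characteristic zero, $S_n$-invariants are a direct summand, so $\sK_n$ acts by $\bigwedge^n\mathcal J=0$. Thus $\sK_n\Delta'_*\La=0$, and $\mathcal H_\La=0$ by Lemma \ref{lem:clean}.

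\sssec{}
Finally, let $\La=k$ be a field of characteristic $\ell$. Choose a complete discrete valuation ring $R$ with residue field $k$ and fraction field of characteristic zero. The fundamental group of $X-\{x,y\}$ is free, so $E$ lifts to $R$.

By the previous paragraph, the constructible complex $\mathcal H_R$ is torsion. If a torsion constructible complex is nonzero, then its derived reduction to $k$ has perverse cohomology in at least two degrees: that of its highest cohomology sheaf, and the one just below that of its lowest. By Lemma \ref{lem:perv}, $\mathcal H_R\otimes k=\mathcal H_k$ lies in a single degree. Hence $\mathcal H_R=0$ and $\mathcal H_k=0$. This proves Theorem \ref{thm:C}. \qed

\begin{thebibliography}{99}

\bibitem{AOV} D. Abramovich, M. Olsson, A. Vistoli, Tame stacks in positive characteristic. Ann. Inst. Fourier 58 (2008).

\bibitem{AGKRRV1} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support. arXiv:2010.01906.

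\bibitem{AGKRRV2} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, Duality for automorphic sheaves with nilpotent singular support. arXiv:2012.07665.

\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle, R. Tange, Complete reducibility and separability. Trans. Amer. Math. Soc. 362 (2010).

\bibitem{BZN} D. Ben-Zvi, D. Nadler, Betti geometric Langlands. Proc. Sympos. Pure Math. 97.2 (2018).

\bibitem{Ram} D. Beraldo, On the geometric Ramanujan conjecture. arXiv preprint, 2021.

\bibitem{BGMRR} R. Bezrukavnikov, D. Gaitsgory, I. Mirkovi\'c, S. Riche, L. Rider, An Iwahori--Whittaker model for the Satake category. arXiv:1806.06527.

\bibitem{Braden} T. Braden, Hyperbolic localization of intersection cohomology. Transform. Groups 8 (2003).

\bibitem{DG} V. Drinfeld, D. Gaitsgory, Geometric constant term functor(s). Selecta Math. 22 (2016).

\bibitem{FR} J. F\ae rgeman, S. Raskin, Non-vanishing of geometric Whittaker coefficients for reductive groups. arXiv:2207.02955.

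\bibitem{FS} L. Fargues, P. Scholze, Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{FKM} M. Finkelberg, V. Krylov, I. Mirkovi\'c, Drinfeld--Gaitsgory--Vinberg interpolation Grassmannian and geometric Satake equivalence, with an appendix by D. Gaitsgory. J. Topol. 13 (2020).

\bibitem{FGV1} E. Frenkel, D. Gaitsgory, K. Vilonen, Whittaker patterns in the geometry of moduli spaces of bundles on curves. Ann. of Math. 153 (2001).

\bibitem{FGV2} E. Frenkel, D. Gaitsgory, K. Vilonen, On the geometric Langlands conjecture. J. Amer. Math. Soc. 15 (2002).

\bibitem{vanishing} D. Gaitsgory, On a vanishing conjecture appearing in the geometric Langlands correspondence. Ann. of Math. 160 (2004).

\bibitem{deJong} D. Gaitsgory, On de Jong's conjecture. Israel J. Math. 157 (2007).

\bibitem{Outline} D. Gaitsgory, Outline of the proof of the geometric Langlands conjecture for $GL_2$. Ast\'erisque 370 (2015).

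\bibitem{strange} D. Gaitsgory, A strange functional equation for Eisenstein series and Verdier duality on the moduli stack of bundles. arXiv:1404.6780.

\bibitem{GLC} D. Gaitsgory, S. Raskin et al., Proof of the geometric Langlands conjecture I--V. arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem{KS} M. Kashiwara, P. Schapira, Sheaves on manifolds. Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{MV} I. Mirkovi\'c, K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings. Ann. of Math. 166 (2007).

\bibitem{NT} D. Nadler, J. Taylor, The Whittaker functional is a shifted microstalk. Transform. Groups 30 (2025).

\bibitem{NY} D. Nadler, Z. Yun, Spectral action in Betti geometric Langlands. Israel J. Math. 232 (2019).

\bibitem{Richardson} R. W. Richardson, Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups. Duke Math. J. 57 (1988).

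\bibitem{Richarz} T. Richarz, Spaces with $\Gm$-action, hyperbolic localization and nearby cycles. J. Algebraic Geom. 28 (2019).

\bibitem{RS} M. Robalo, P. Schapira, A lemma for microlocal sheaf theory in the $\infty$-categorical setting. Publ. RIMS 54 (2018).

\bibitem{Schieder} S. Schieder, Geometric Bernstein asymptotics and the Drinfeld--Lafforgue--Vinberg degeneration for arbitrary reductive groups. arXiv preprint, 2016.

\bibitem{Seshadri} C. S. Seshadri, Geometric reductivity over arbitrary base. Adv. Math. 26 (1977).

\end{thebibliography}

\end{document}
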